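# Witt groups of regular rings at the prime 2: Knebusch's conjecture, purity, and Grothendieck–Serre

Claude

*Autonomous unpublished manuscript*

**Abstract.** Knebusch's conjecture asserts that the Witt ring of a regular local ring injects into that of its fraction field. It was recently proved when 2 is a unit. We show that without this hypothesis it is false, already for a binary form in dimension two. We compute the kernel in dimension two and show that purity fails in dimension three. For quadratic forms the answer is positive in low dimensions: we prove the Grothendieck–Serre conjecture for orthogonal groups of nonsingular forms over excellent regular local rings of mixed characteristic (0,2) and dimension at most five, with arbitrary ramification. The method is the Banagl–Ranicki computation of hyperquadratic L-groups from the universal chain bundle.

## 1. Introduction

For a commutative ring $R$, let $W(R)$ be the Witt ring of nonsingular symmetric bilinear forms modulo metabolic forms. Let $W_q(R)$ be the Witt group of nonsingular quadratic forms. They agree when $2\in R^\times$.

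Let $A$ be a regular local ring with fraction field $F$ and residue field $k$. Call $A$ *dyadic* if $\operatorname{char}F=0$ and $\operatorname{char}k=2$. Put
$$W_{nr}(A)=\bigcap_{\operatorname{ht}\mathfrak p=1}\operatorname{im}\big(W(A_{\mathfrak p})\to W(F)\big).$$
There are three classical questions.

1. Is $W(A)\to W(F)$ injective? This is known as Knebusch's conjecture ([Kn]; see [Tu]).
2. Is its image $W_{nr}(A)$? This is purity.
3. Is $W_q(A)\to W_q(F)$ injective? This is the Grothendieck–Serre conjecture for orthogonal groups of nonsingular forms.

### Previous results

Knebusch proved (1) in dimension one. The kernel is always a nil ideal [CRW].

Most later work, including the usual formulation of the Gersten conjecture for Witt groups, assumes $2\in A^\times$. Under that assumption all three answers are positive in dimension at most four [Oj, Pa, BW], for rings containing a field [BGPW], and for unramified rings [Ja]. In December 2026 Tursunbaev [Tu] proved (1) and (3) whenever $2\in A^\times$. He uses Gabber's alterations of odd degree, which are unavailable for dyadic rings.

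Without the assumption on 2, statement (3) is known for henselian rings, rings containing a field [FP], unramified rings ([Če]; [Li] treats all reductive groups), and rings of dimension at most two (see [Gu]). Statement (2) is known in dimension two [CS].

In algebraic K-theory, Gersten injectivity was disproved in 2026 in residue characteristics 3 and 5 [Fe, OA]. The shape of our rings was suggested by Feld's example.

### New results

**Theorem A.** *Let $k$ be a field of characteristic 2, and $V$ a complete discrete valuation ring with uniformizer 2 and residue field $k$. Take either*

- (i) $A=V[[x,y]]/(2-x^2-ty^2)$ *and* $\varphi=\begin{pmatrix}xy&1\\1&txy\end{pmatrix}$, *where $t\in V$ has nonsquare residue; or*
- (ii) $A=V[[x,y,z]]/(2-xz-y^2)$ *and* $\varphi=\begin{pmatrix}xy&1\\1&yz\end{pmatrix}$.

*Then $A$ is a dyadic regular local ring. The form $\varphi$ is nonsingular, hyperbolic over $A[1/2]$, and nonzero in $W(A)$.*

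So (1) is false in general, and the hypothesis on 2 in Tursunbaev's theorem on $W$ cannot be removed.

Now let $A$ be excellent and dyadic. A *dyadic branch* is a maximal ideal $v$ of the normalization of $A/\mathfrak p$, where $\mathfrak p$ is a prime containing 2 with $\dim A/\mathfrak p=1$. Using Scharlau transfers, define
$$\Delta(A)=W(k)\Big/\sum_{v}\operatorname{tr}_{k(v)/k}W(k(v)),$$
where $v$ runs over the dyadic branches.

**Theorem B.** *Let $A$ be an excellent dyadic regular local ring. There are exact sequences*
$$0\to\Delta(A)\to W(A)\to W_{nr}(A)\to0\qquad\text{if }\dim A=2,$$
$$W(A)\to W_{nr}(A)\to\Delta(A)\to0\qquad\text{if }\dim A=3.$$

**Corollary.**

- (a) *Fix a field $k$ of characteristic 2 and $d\ge2$. Injectivity (1) fails for some excellent dyadic regular local ring of dimension $d$ with residue field $k$ if and only if $d\geq3$ or $k$ has a finite extension of even degree.*
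- (b) *Purity (2) fails for a complete three-dimensional regular local ring with residue field $\mathbb F_2$.*

**Theorem C.** *Let $A$ be a dyadic regular local ring. Suppose that $\dim A\le4$, or that $A$ is excellent of dimension 5. Then $W_q(A)\to W_q(F)$ is injective. For every nonsingular quadratic form $q$ over $A$, generically trivial torsors under $O(q)$ or $SO(q)$ are trivial.*

**Theorem D.** *For every regular noetherian domain $A$ of dimension at most 3, the map $W_q(A)\to W_q(\operatorname{Frac}A)$ is injective.*

Theorem D removes the hypothesis $1/2\in A$ from a theorem of Ojanguren and Pardon [Oj, Pa]. We do not settle (3) for ramified dyadic rings outside the range of Theorem C.

### Method

Let $H_R=\widehat H^0(\mathbb Z/2;R)$. This is the group $R/2R$ with the module structure $c\cdot h=c^2h$. Building on Weiss [We] and Connolly–Ranicki [CR], Banagl and Ranicki [BR] compute the difference between quadratic and symmetric L-theory from a length-one projective resolution of $H_R$. They apply this to $\mathbb Z[x]$.

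Such a resolution exists for every dyadic regular local ring essentially of finite type over $\mathbb Z$, however singular its reduction modulo 2 may be. We use three of the resulting hyperquadratic invariants. Degree 0 detects the forms in Theorem A. Degree 1 controls Theorem C. Degree 3, the generalized Arf invariant, gives Theorem D.

## 2. Proof of Theorem A

Let $(P,\varphi)$ be a nonsingular symmetric bilinear form over a commutative ring $R$. Its Wu class
$$w:P\to H_R,\qquad w(p)=\varphi(p,p),$$
is $R$-linear. Regard $\varphi^{-1}:P^*\to P$ as an element of $P\otimes_RP$, and put
$$\theta(P,\varphi)=(w\otimes w)(\varphi^{-1})\in H_R\otimes_RH_R.$$
This is a component of the algebraic normal invariant of [BR]. For fields of characteristic 2, compare Kato [Ka].

**Lemma 2.1.** *The invariant $\theta$ defines a homomorphism $W(R)\to H_R\otimes_RH_R$.*

*Proof.* It is additive under orthogonal sums. Suppose that $L=L^\perp$ is a direct summand of $P$. Then $w$ factors through $P/L$. The image of $\varphi^{-1}$ in $P/L\otimes P/L$ is the restriction of the inverse form to $(P/L)^*=\varphi(L)$. This restriction is zero, so $\theta$ vanishes on metabolic forms. ∎

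*Proof of Theorem A.* In each case the defining equation lies outside the square of the maximal ideal of the power series ring. So $A$ is regular. Also $\dim A/2A=\dim A-1$, so $A$ is dyadic.

Put $(a,b)=(x,ty)$ in case (i) and $(a,b)=(z,y)$ in case (ii). Then
$$ax+by=2,\qquad \varphi=\begin{pmatrix}xy&1\\1&ab\end{pmatrix},\qquad \det\varphi=-(1-ax)^2\in A^\times.$$
The vectors $(a,-y)$ and $(b,-x)$ have self-pairings $ay(ax+by-2)=0$ and $bx(ax+by-2)=0$. Their determinant is $2(1-ax)$, so they form a basis over $A[1/2]$. Hence $\varphi$ is hyperbolic there.

Now pass to the quotient of $A$ given by
$$R=k[x,y]/(x^2,y^2)\quad\text{in (i)},\qquad R=k[x,y,z]/(x^2,y^2,z^2,xz)\quad\text{in (ii)}.$$
Every element of the maximal ideal $\mathfrak n$ of $R$ has square zero. So $\mathfrak n$ annihilates $H_R$, and $H_R\otimes_RH_R=R\otimes_{k^2}R$. Since $\varphi^{-1}\equiv\begin{pmatrix}0&1\\1&0\end{pmatrix}$ modulo $\mathfrak n$,
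$$\theta(\varphi_R)=xy\otimes ab+ab\otimes xy.$$
In both cases $xy$ and $ab$ are linearly independent over $k^2$. So $\theta(\varphi_R)\ne0$, and $\varphi\neq0$ in $W(A)$. ∎

## 3. Results used in the remaining proofs

Write $L^q_n$ for quadratic L-groups, $L^s_n$ for 4-periodic symmetric L-groups, and $\widehat L_n$ for 4-periodic hyperquadratic L-groups. They commute with filtered colimits of rings and fit into an exact sequence
$$\cdots\to\widehat L_{n+1}\to L^q_n\to L^s_n\to\widehat L_n\to\cdots.$$
Ranicki's nonperiodic symmetric groups are written $L^n(R,\epsilon)$. Thus $L^s_n(R)=\operatorname{colim}_jL^{n+4j}(R,1)$.

**(F1) Low degrees** [Ra]. We have $L^q_0=W_q$ and $L^0(R,1)=W(R)$. The group $L^q_2$ is the Witt group of $(-1)$-quadratic forms. The groups $L^1(R,\epsilon)$ and $L^q_{\rm odd}(R)$ are Witt groups of formations, and a formation whose two lagrangians have a common lagrangian complement represents zero.

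In particular $L^q_{\rm odd}$ vanishes for local rings. Indeed, after adding a trivial formation, a common complement exists over the residue field, and it lifts.

For a field $K$, we have $L^s_n(K)=W(K)$ if $4\mid n$, or if $n$ is even and $\operatorname{char}K=2$. Otherwise $L^s_n(K)=0$.

**(F2) The universal chain bundle** [BR, §§1.5, 2.6; CR; We]. Suppose that 2 is a nonzerodivisor in $R$, and that $H_R$ has a resolution $C=(C_1\to C_0)$ by finitely generated projective modules. Then:

- The skew-suspensions $L^n(R,\epsilon)\to L^{n+2}(R,-\epsilon)$ are isomorphisms for $n\ge0$.
- The universal chain bundle is the sum of the even shifts of a chain bundle $(C,\gamma)$.
- The algebraic normal invariant, projected to the unshifted summand, gives an isomorphism
$$\widehat L_1(R)\cong\ker\big(J_\gamma:Q^1(C)\to\widehat Q^1(C)\big),\qquad Q^1(C)=H_1\big((C\otimes_RC)^{h\mathbb Z/2}\big).$$

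**(F3) Surgery in dimension two** [C+, Theorems 5 and 6]. For a regular ring $R$ of dimension at most 2, we have $L^1(R,-1)\cong L^s_{-1}(R)$.

**(F4) Approximation** [Po]. Every regular local ring is a filtered colimit of regular local rings essentially of finite type over $\mathbb Z$. After localizing these rings, we may take all the maps to be local.

**(F5) Descent and dévissage** [CHN]. On regular noetherian schemes of finite dimension, $L^q$ and $L^s$ are Nisnevich sheaves of spectra. So is the cofibre $\widehat L$ of $L^q\to L^s$.

Write $L(X\text{ on }Z)$ for the fibre of $L(X)\to L(X\setminus Z)$. If $Z$ is regular of codimension $c$ with trivial normal determinant, pushforward gives
$$L^s_{n+c}(Z)\cong L^s_n(X\text{ on }Z).$$
The statements for Grothendieck–Witt theory in [CHN] give those for L-theory through the fibre sequence $K_{h\mathbb Z/2}\to GW\to L$.

**(F6) Cohomological dimension** [Ni]. On a noetherian scheme of finite dimension, a class in $H^s_{\rm Nis}$ of any abelian sheaf vanishes outside a closed subset of codimension at least $s$. In particular, cohomology vanishes above the dimension.

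### The coniveau spectral sequence

Let $X=\operatorname{Spec}A$ with $A$ regular local. As in [BW], filtering by codimension of support and applying (F5) gives
$$E_1^{c,n}=\bigoplus_{z\in X^{(c)}}L^s_n(k(z))\ \Longrightarrow\ L^s_{n-c}(A),\qquad d_r:E_r^{c,n}\to E_r^{c+r,\,n+r-1}.\tag{3.1}$$
The odd rows vanish. The rows $n\equiv0\pmod4$ are the Gersten–Witt complex. The rows $n\equiv2\pmod4$ have terms only at points of characteristic 2.

The same construction applies to any regular scheme $T$ finite over $X$. We use the duality given by $R\mathrm{Hom}_A(\mathcal O_T,A)$, which on each component is a shifted free module of rank one. Witt groups of residue fields are taken with the induced coefficient lines.

Restriction of scalars preserves these dualities and the dimensions of supports. So finite maps between such schemes induce maps of spectral sequences, after reindexing by dimension. On residue fields they are Scharlau transfers.

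Write
$$G_j(T)=\bigoplus_{\dim\overline{\{z\}}=j}W(k(z))$$
for the Gersten–Witt complex indexed by dimension, with differential $\partial$.

If $T$ has pure dimension one, then $\partial:G_1(T)\to G_0(T)$ is the second residue map, and it is **surjective**. Indeed, each component is the spectrum of a semilocal principal ideal domain. If $\pi$ generates one maximal ideal and $u$ is a unit, then $\langle u\pi\rangle$ has residue $\langle\bar u\rangle$ there and zero elsewhere. When $T$ has characteristic 2, its L-theory is 2-periodic, so the same surjectivity holds in row 2.

## 4. Hyperquadratic L-theory of regular local rings

**Proposition 4.1.** *Let $A$ be a regular local ring with $2\neq0$.*

- (a) *The map $W(A)\to L^s_0(A)$ is an isomorphism.*
- (b) *We have $L^s_{-1}(A)=0$. The same holds for semilocal regular domains of dimension 2 with $2\ne0$.*
- (c) *If $g\in A$ is a nonzerodivisor on $A/2A$, then $\widehat L_1(A)\to\widehat L_1(A[1/g])$ is injective.*

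*Proof.* For the assertions about local rings, (F4) lets us assume that $A$ is essentially of finite type over $\mathbb Z$. The hypothesis in (c) passes to the approximating rings. They are factorial, and a common prime factor of 2 and $g$ there would give a common nonunit factor in $A$.

If 2 is a unit, then $H_A=0$. Otherwise put $d=\dim A$. The Frobenius of $A/2A$ is finite, so $H_A$ is finitely generated. The ring $A/2A$ is Cohen–Macaulay of dimension $d-1$, and the squares of a regular sequence form a regular sequence. Thus $\operatorname{depth}_AH_A=d-1$. By the Auslander–Buchsbaum formula, $H_A$ has a finite free resolution $C$ of length one. Hence (F2) applies.

This proves (a). It also identifies $L^s_{-1}(A)$ with $L^1(A,-1)$. In the semilocal case of (b), that identification is (F3).

Since 2 is a nonzerodivisor, skew-symmetric forms are alternating. An element of $L^1(A,-1)$ is therefore represented by two lagrangians $L,L'$ of a symplectic module. Over a field, a suitable symplectic basis gives
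$$L=\langle e_1,\dots,e_n\rangle,\qquad L'=\langle e_1,\dots,e_r,f_{r+1},\dots,f_n\rangle,$$
and the vectors $e_i+f_i$ span a common lagrangian complement. The lagrangian complements of $L$ are parametrized by symmetric matrices. So common complements chosen over the residue fields lift to one over $A$, by the Chinese remainder theorem and Nakayama's lemma. This proves (b).

For (c), note that $H_j(C\otimes C)=\operatorname{Tor}^A_j(H_A,H_A)$ vanishes for $j\ge2$. Therefore
$$\widehat L_1(A)\subset Q^1(C)=\operatorname{Tor}^A_1(H_A,H_A)^{\mathbb Z/2}\subset C_1\otimes_AH_A.$$
Since $H_{A[1/g]}=H_A[1/g]$, the universal chain bundle of $A$ localizes to that of $A[1/g]$. So these inclusions commute with localization. The element $g$ acts on $H_A$ as multiplication by $g^2$, which is injective. Hence $C_1\otimes H_A$ injects into its localization, and so does $\widehat L_1(A)$. ∎

## 5. Proof of Theorem B and the Corollary

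Let $d=\dim A$. Proposition 4.1(a), applied to $A$ and its height-one localizations, gives $L^s_0(A)=W(A)$ and $E_2^{0,0}=W_{nr}(A)$ in (3.1).

We claim that $E_2^{d,2}=\Delta(A)$. This group is the cokernel of
$$d_1:\bigoplus_{2\in\mathfrak p,\ \dim A/\mathfrak p=1}W(k(\mathfrak p))\to W(k).$$
The normalization of $A/\mathfrak p$ is finite over $A$, by excellence. By functoriality, the component of $d_1$ at $\mathfrak p$ factors as
$$W(k(\mathfrak p))\to\bigoplus_{v}W(k(v))\xrightarrow{\ \operatorname{tr}\ }W(k),$$
where $v$ runs over the maximal ideals of that normalization. The first map is surjective, which proves the claim.

If $d=2$, the spectral sequence degenerates at $E_2$. The only terms of total degree zero are $E_2^{2,2}$ and $E_2^{0,0}$. This gives the first sequence.

If $d=3$, the only possible higher differential leaving $E^{0,0}$ or entering $E^{3,2}$ is
$$d_3:W_{nr}(A)\to\Delta(A).$$
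Its kernel is the image of $W(A)$. Its cokernel is $E_\infty^{3,2}\subset L^s_{-1}(A)$, which is zero by Proposition 4.1(b). This gives the second sequence. ∎

*Proof of the Corollary.* Let $V$ be as in Theorem A. Let $f\in V[x_1,\dots,x_d]$ be homogeneous of degree at least 2. Suppose that its reduction $\bar f$ has no nontrivial zero over any odd-degree extension of $k$. Put
$$A=V[[x_1,\dots,x_d]]/(2-f).$$
In the valuation ring of a dyadic branch $v$, the $x_i$ are not all zero and satisfy $\bar f=0$. Dividing by one of least valuation gives a nontrivial zero of $\bar f$ over $k(v)$. So $[k(v):k]$ is even, and all transfers have even rank. Hence $\Delta(A)\ne0$.

For (b), write $\mathbb F_{16}=\mathbb F_2(\alpha)$ and take
$$\bar f=N_{\mathbb F_{16}/\mathbb F_2}(x_1+\alpha x_2+\alpha^2x_3).$$
Over every odd-degree extension of $\mathbb F_2$, the element $\alpha$ still has degree four. So $\bar f$ has the required property, and Theorem B applies.

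For (a) with $d\ge3$, adjoin power series variables to the ring in Theorem A(ii).

Let $d=2$. If $k$ has an extension of even degree, it has a simple one: take a primitive element if $k$ is perfect, and a square root otherwise. Let $\bar f$ be the homogenized minimal polynomial, and apply Theorem B.

If $k$ has no such extension, it is perfect, and $W(k)=\mathbb Z/2$ by rank. The transfer from any dyadic branch is then surjective. So $\Delta(A)=0$ for every $A$ with residue field $k$. ∎

## 6. The Gersten–Witt complex is exact at curves

This section is needed only for dimension five.

**Lemma 6.1.** *Let $A$ be an excellent dyadic regular local ring of dimension $d\ge3$, and $X=\operatorname{Spec}A$. Then $G_2(X)\to G_1(X)\to G_0(X)$ is exact.*

*Proof.* A *curve* will mean a regular finite $X$-scheme of pure dimension one. A *surface* will mean a regular finite $X$-scheme of pure dimension two on which 2 is a nonzerodivisor.

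**Step 1. The complex of a surface $S$ is exact at $G_1(S)$.** By the coniveau spectral sequence for $S$, the homology there is a quotient of $L^s_{-1}(S)$. This vanishes by Proposition 4.1(b).

**Step 2. Embedding in a surface.** Let $T$ be finite over $X$, of dimension at most one, and of embedding dimension at most two at its closed points. We show that $T$ is a closed subscheme of a surface having the same closed points.

Embed $T$ in $\mathbb P^N_A$, with ideal $I$. Cut successively by $N+d-2$ hypersurfaces of large degree containing $T$. If $P$ is the current intersection, choose the next equation so that:

- it is a regular parameter of $P$ at each closed point of $T$;
- it is nonzero at every generic point of $P_k$ and of $P_{A/2A}$ that lies outside $T$.

Before each cut, $P$ is regular of dimension at least three at the closed points of $T$. The bound on embedding dimension and Serre vanishing therefore let us meet the first condition. By homogeneous prime avoidance, we can then add a section of $I^2$ to meet the second.

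After $N+1\le N+d-2$ cuts, the closed fibre is set-theoretically contained in $T$. So the final intersection is finite over $X$, has the same closed points as $T$, and is regular of dimension two.

Before each cut, the components of $P_{A/2A}$ through a closed point of $T$ have dimension at least two, so they do not lie in $T$. The second condition thus keeps 2 nonzero in these local rings. The final intersection is therefore a surface.

**Step 3. Generators.** Put $M=G_1(X)/\partial G_2(X)$. Consider triples $(B,v,\gamma)$, where $B$ is a curve, $v$ is a closed point, and $\gamma\in G_1(B)$ has $\partial\gamma$ supported at $v$.

Their images generate $M$. Indeed, normalizations of one-dimensional integral closed subschemes of $X$ are curves, and $\partial:G_1(B)\to G_0(B)$ is surjective.

The image of a triple depends only on the extension $l=k(v)$ of $k$ and on $\partial\gamma\in W(l)$. To see this, take two triples with the same data and glue their curves along $\operatorname{Spec}l$. The glued scheme has embedding dimension at most two, so it lies in a surface $S$. The difference $\gamma-\gamma'$ is a cycle in $G_1(S)$, hence a boundary by Step 1. Its image in $M$ is zero.

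For each finite extension $l/k$, Step 2 embeds $\operatorname{Spec}l$ as the closed point of a local surface $S_l$, with regular parameters $x,y$. The curve $y=0$ has residue field $l$. We thus obtain homomorphisms $s_l:W(l)\to M$ whose images generate $M$.

**Step 4. Transfers.** Let $l'/l$ be a simple finite extension. Lift a homogenized minimal polynomial to a form $h(x,y)$ on $S_l$. In the blow-up of the closed point, the strict transform of $h=0$ meets the exceptional divisor in the reduced point $\operatorname{Spec}l'$. It is therefore a curve, finite over $S_l$, with residue field $l'$.

Compare this curve with $y=0$, using Step 1 on $S_l$. This gives $s_{l'}=s_l\circ\operatorname{tr}_{l'/l}$.

Every finite extension is a tower of simple ones, so $M=s_k(W(k))$. Since $\partial s_k=\mathrm{id}$, the map $\partial:M\to W(k)$ is injective. ∎

## 7. Quadratic forms

Let $A$ be a regular domain of finite dimension, with fraction field $F$, and put $X=\operatorname{Spec}A$. Let $\mathcal L_t$ be the Nisnevich sheaf associated with $L^q_t$. By (F5) there is a spectral sequence, natural in open subsets $U\subset X$,
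$$H^s_{\rm Nis}(U,\mathcal L_t)\Longrightarrow L^q_{t-s}(U).\tag{7.1}$$
The sheaves $\mathcal L_t$ vanish for odd $t$, by (F1). The sheaf $\mathcal L_2$ is supported on $Y=V(2)$, since symplectic forms over local rings are hyperbolic.

**Lemma 7.1.** *A class $\xi\in\ker(W_q(A)\to W_q(F))$ has zero image in $H^0(X,\mathcal L_0)$.*

*Proof.* Represent $\xi$ by a form $q$. Let $R$ be a henselized local ring of an étale $X$-scheme. Then $R$ is regular, and $q$ is hyperbolic over its fraction field.

The scheme of lagrangians of $q_R$ is smooth and projective over $R$. A regular system of parameters gives a valuation ring of $\operatorname{Frac}R$ that dominates $R$ and has the same residue field. By properness, a generic lagrangian specializes to one over that residue field. By Hensel's lemma it lifts to $R$. So all stalks of the section vanish. ∎

### Proof of Theorem C

Let $d=\dim A\le5$, and let $\xi\in W_q(A)$ vanish over $F$.

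**Step 1. The class is supported in codimension at least three.** By Lemma 7.1, the first possible term of $\xi$ in (7.1) is represented by a class in $H^2_{\rm Nis}(Y,\mathcal L_2|_Y)$. By (F6), this class dies after removing a closed subset of codimension at least two in $Y$, hence at least three in $X$.

The finitely many remaining terms lie in cohomological degrees $s\ge4$. We remove them in turn by (F6). So $\xi$ lifts to
$$\tilde\xi\in L^q_0(X\text{ on }Z),\qquad\operatorname{codim}Z\ge3.$$

**Step 2. The symmetrization of $\tilde\xi$ dies after enlarging $Z$.** The columns $c\ge3$ of (3.1) form a spectral sequence converging to
$$\operatorname*{colim}_{\operatorname{codim}Z\ge3}L^s_*(X\text{ on }Z).$$
Since $d\le5$, only $E^{4,4}$ can contribute in total degree zero. The group $E_2^{4,4}$ is the homology of $G_*(X)$ in degree $d-4$, and it vanishes:

- for $d\le3$, trivially;
- for $d=4$, because the residue map of a regular one-dimensional closed subscheme is surjective;
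- for $d=5$, by Lemma 6.1.

So we may enlarge $Z$, keeping its codimension at least three, until $\tilde\xi$ maps to zero in $L^s_0(X\text{ on }Z)$.

**Step 3. The hyperquadratic obstruction vanishes.** By exactness, $\tilde\xi$ is the boundary of some $\tilde\eta\in\widehat L_1(X\text{ on }Z)$. Let $\eta$ be its image in $\widehat L_1(A)$. Then $\xi$ is the boundary of $\eta$.

By prime avoidance, choose $g$ vanishing on $Z$ and lying in no height-one prime containing 2. Then $g$ is a nonzerodivisor on $A/2A$, and $\eta$ vanishes over $A[1/g]$. Proposition 4.1(c) gives $\eta=0$. Hence $\xi=0$.

**Step 4. Torsors.** By Witt cancellation over local rings [Ba, Ch. III, §4], nonsingular quadratic forms that are isometric over $F$ are now isometric over $A$. This is the assertion for $O(q)$.

For $q$ of positive rank, a reflection shows that the Dickson invariant $O(q)(A)\to\mathbb Z/2$ is surjective. So $H^1(A,SO(q))\to H^1(A,O(q))$ has trivial kernel. This gives the assertion for $SO(q)$. ∎

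### Proof of Theorem D

We describe $\mathcal L_2$ by the generalized Arf invariant. The following is a local-ring version of the degree-three formula of [BR]. For fields, compare [Ka].

**Lemma 7.2.** *Let $R$ be a local ring. Let $N_R\subset H_R\otimes_RH_R$ be the subgroup generated by the elements*
$$r(a,c)=a\otimes(c+ac^2),\qquad a,c\in R/2R.$$
*There is a natural isomorphism $L^q_2(R)\cong(H_R\otimes_RH_R)/N_R$.*

*Proof.* The expression $r(a,c)$ is additive in $c$. Direct expansion gives
$$r(e^2a,c)=r(a,e^2c),\qquad r(a+a',c)=r(a,c)+r(a',c)+c\cdot(a\otimes a'+a'\otimes a).\tag{7.2}$$
In particular $a\otimes a'\equiv a'\otimes a$ modulo $N_R$.

A nonsingular $(-1)$-quadratic form is a symplectic module with a quadratic refinement $\mu$ taking values in $R/2R$. Choose a symplectic basis and take
$$\sum_i\mu(e_i)\otimes\mu(f_i).$$
Over a local ring, any two symplectic bases are related by a sequence of the following moves:

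1. $f_i\mapsto f_i+ce_i$;
2. $(e_i,f_i)\mapsto(f_i,-e_i)$;
3. $e_j\mapsto e_j+ce_i$ and $f_i\mapsto f_i-cf_j$, for $i\ne j$.

The first changes the sum by $r(\mu(e_i),c)$. The second transposes one tensor. The third leaves the sum unchanged. Hyperbolic forms give zero, so we obtain a homomorphism on $L^q_2(R)$.

For the inverse, send $a\otimes b$ to the plane $[a,b]$ with $\mu(e)=a$ and $\mu(f)=b$. The planes $[a,0]$ and $[0,b]$ are hyperbolic. In the Witt group:

- move 2 gives $[a,b]=[b,a]$;
- move 3 on $[a,b]\perp[a',b]$, with $c=1$, gives additivity;
- move 3 on $[a,0]\perp[0,b]$ gives $[c^2a,b]=[a,c^2b]$;
- move 1 on $[a,0]$ gives $[a,c+ac^2]=0$.

So the inverse is well defined. ∎

Now let $A$ be a regular domain of dimension at most 3. For an étale $A$-algebra $R$, the relative Frobenius of $R/2R$ over $A/2A$ is an isomorphism. So $H_R=R\otimes_AH_A$, and $R\mapsto H_R\otimes_RH_R$ is a quasi-coherent sheaf $\mathcal E_0$.

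Choose a totally ordered family of generators $h_i$ of $H_A$. Put $\mathcal E_1=\bigoplus_{i\le j}\mathcal O_X$, and define an additive map of sheaves
$$\wp:\mathcal E_1\to\mathcal E_0,\qquad(c_{ij})\mapsto\sum_ir(h_i,c_{ii})+\sum_{i<j}c_{ij}\cdot(h_i\otimes h_j+h_j\otimes h_i).$$
This is the analogue of the map $M\mapsto M-MXM$ in [BR]. By (7.2), its image on each stalk $R$ is $N_R$. Lemma 7.2 therefore gives an exact sequence
$$0\to\ker\wp\to\mathcal E_1\to\mathcal E_0\to\mathcal L_2\to0.$$

Quasi-coherent sheaves have no higher Nisnevich cohomology on the affine scheme $X$. Hence, by (F6),
$$H^2_{\rm Nis}(X,\mathcal L_2)\cong H^4_{\rm Nis}(X,\ker\wp)=0.$$
The spectral sequence (7.1) now shows that $W_q(A)$ injects into $H^0(X,\mathcal L_0)$. Lemma 7.1 completes the proof. ∎
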